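# Relaxation law and damping of oscillations in noise-induced modulation instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a rigorous description of the transient stage of the modulation instability in the focusing Nonlinear Schrödinger equation, for a condensate with random noise of amplitude $\epsilon$ in a long periodic box. We prove that the running time average of the fourth moment is asymptotically $2-m$, where the elliptic parameter $m$ solves $E(m)-(1-m)K(m)=\ln(1/\epsilon)/t$. Breathers, counted through the Lax pair, pass a given point with mean period $2K(m)$, which tends to $\pi$. For Gaussian noise we prove that the oscillations of every moment decay at least as $t^{-1/2}$, up to logarithmic factors, and that the fourth moment approaches its Rayleigh value without time averaging.

## I. Introduction.

The modulation instability (MI) of a uniform wave train [1,2] is governed by the focusing Nonlinear Schrödinger (NLS) equation. We consider it in a periodic box of length $L$,
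$$
i\Psi_t+\tfrac12\Psi_{xx}+(|\Psi|^2-1)\Psi=0,\qquad \Psi|_{t=0}=1+\epsilon\xi(x),\qquad \xi=\sum_{k\in\mathcal K}\xi_ke^{ikx},\tag{1}
$$
where $\mathcal K=(2\pi/L)\mathbb Z$. The modes $0<|k|<2$ are unstable, with maximal growth rate 1. The nonlinear stage therefore begins near the time
$$\Lambda=\ln(1/\epsilon).$$
An overline denotes the average over the box, $\langle\cdot\rangle$ the ensemble average, and a star the complex conjugate.

Agafontsev and Zakharov [3,4] simulated this problem, with the same time variable and $x$ rescaled by $\sqrt2$. They found that the moments of $|\Psi|$ oscillate around their Rayleigh values, with $\langle|\Psi|^4\rangle\to2$. They fitted the oscillations with period $\pi$, amplitude $\propto t^{-3/2}$ and phase shift $\propto t^{-1/2}$. Damped oscillations were later observed in optical fibers [5] and studied further numerically [6].

The existing statistical theory concerns the final stationary state. That state is modeled by a soliton gas [7], which yields the value 2 [8] and underlies formulas for the amplitude distribution [9]. Convergence to the gas is assumed in these derivations. The time evolution has been found for fixed $L$ as $\epsilon\to0$ [10] and for localized perturbations [11]. Neither result covers random noise in a box much longer than $\Lambda$, where the damped oscillations occur. We know of no analytical description of the transient in that regime, and we give one here, starting directly from Eq. (1).

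We assume that the $\xi_k$ are independent and that, for some fixed $a>0$,
$$
\sum_k(1+|k|)^3|\xi_k|\le L^a,\qquad \sup_{y\in\mathbb C}\mathbb P(|\xi_k-y|\le\delta)\le L^a\delta\quad(0<k<2,\ \delta>0).\tag{2}
$$
This includes the random-phase noise of [3]. Let $K(m)$ and $E(m)$ be the complete elliptic integrals with parameter $m$. Put $m=1$ for $t\le\Lambda$, and define $m(t)\in(0,1)$ for $t>\Lambda$ by
$$
E(m)-(1-m)K(m)=\Lambda/t.\tag{3}
$$
The left side has derivative $K/2$, so $\Lambda/t\le m\le4\Lambda/\pi t$ for $t\ge\Lambda$. Let $\mathcal N(x,t)$ be the number of Akhmediev breathers that have passed the point $x$, defined spectrally in Eq. (12).

**Theorem 1.** *For all $a,p>0$ there are $C,c_0>0$ with the following property. If $C\le L\le\epsilon^{-c_0}$, then with probability at least $1-L^{-p}$, for all $x$ and all $0\le t\le L/\ln^2L$, we have $|\Psi|\le C\ln L$ and*
$$
\int_0^t\overline{|\Psi|^4}\,dt_1=(2-m)\,t+O(\ln^2L),\tag{4}
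$$
$$
\mathcal N(x,t)=\frac t\pi\big[E(1-m)-mK(1-m)\big]+O(\ln^2L).\tag{5}
$$

For example, if $L=\Lambda^q$ with fixed $q>1$, the errors are $O(\ln^2\Lambda)$, while the main terms vary on the scale $\Lambda$.

For $t>\Lambda$, differentiate the main terms using (3) and Legendre's relation. This gives the fourth moment $\kappa$ and the breather period $T$, both averaged over times long compared with $\ln^2L$:
$$
\kappa=m+\frac{2E(m)}{K(m)},\qquad T=2K(m).\tag{6}
$$
Thus $\kappa$ goes from 1 to 2, and $T$ decreases to $\pi$. For $t\gg\Lambda$ the main terms behave as
$$
\kappa\simeq2-\frac{2\Lambda^2}{\pi^2t^2},\qquad T\simeq\pi+\frac\Lambda t,\qquad 2\pi\mathcal N\simeq2t-\frac{2\Lambda}{\pi}\Big(\ln\frac{4\pi t}{\Lambda}+1\Big).\tag{7}
$$
The kinetic energy follows from the conservation of $\overline{|\Psi_x|^2}-\overline{|\Psi|^4}$.

The second result concerns the ensemble moments at a given time.

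**Theorem 2.** *Let $\xi_k=L^{-1/2}e^{-k^2/\theta^2}\zeta_k$, with independent standard complex Gaussians $\zeta_k$. For all $\theta>0$ and $n\ge1$ there are $C,c_0>0$ such that, if $C\le L\le\epsilon^{-c_0}$, $\Lambda\le t\le L/\ln^4L$ and $0\le\tau\le2\pi$, then*
$$
\big|\langle|\Psi(x,t+\tau)|^n\rangle-\langle|\Psi(x,t)|^n\rangle\big|\le C(\ln L)^{n+1}(\Lambda/t)^{1/2},\tag{8}
$$
$$
\big|\langle|\Psi(x,t)|^4\rangle-2\big|\le C(\ln L)^5(\Lambda/t)^{1/4}.\tag{9}
$$

These results do not cover everything observed in [3]. The exponent $1/2$ in (8) is weaker than the fitted $3/2$, and we identify the limit only for the fourth moment. We also do not prove that the extrema of the moments follow the phase $2\pi\mathcal N$. If they do, (7) replaces the fitted $t^{-1/2}$ phase shift by a logarithmic one.

## II. Analytical methods.

We follow the growth in time of the Lax eigenfunction. The noise stops this growth at the level $\epsilon^{-1/2}$, which leads to an explicitly solvable obstacle problem.

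Obstacle problems and $g$-functions entered integrable asymptotics in [13,14], and the expansion at resonant points is that of finite-gap perturbation theory [10]. Lemma 2 is a version of the bilinear identity of soliton theory [15]. The idea of varying one random parameter comes from Wegner-type estimates [16], and the dilation in Section V is modeled on changes of variables for log-gases [17].

The constants $C,c,C_0$ may change from line to line, and $C_0$ depends only on $a$. We fix $c_0$ last, so that $\epsilon^{1/4}L^C$ is small for every $C$ that occurs. Throughout, $t\le L$. The conservation laws and the Gagliardo–Nirenberg inequality bound the $H^3$ norm by a polynomial in $L$ and its initial value. Hence $|\Psi|+|\Psi_x|+|\Psi_{xx}|\le L^{C_0}$.

**Transfer matrix.** Equation (1) is the compatibility condition [12] of $\Phi_x=U\Phi$ and $\Phi_t=V\Phi$, where
$$
U=\begin{pmatrix}-i\lambda&\Psi\\-\Psi^*&i\lambda\end{pmatrix},\qquad V=\lambda U+\frac i2\begin{pmatrix}|\Psi|^2-1&\Psi_x\\\Psi_x^*&1-|\Psi|^2\end{pmatrix}.
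$$
Define $M(\lambda;x,t)$ by $M_t=VM$ and $M|_{t=0}=I$. It is entire in $\lambda$, has determinant 1, is unitary for real $\lambda$, and satisfies $M_x=U(t)M-MU(0)$. Estimating the Hermitian part of $V$ gives
$$
\ln\|M\|\le t\,|\mathrm{Im}\,\lambda|\,(2|\lambda|+L^{C_0}).\tag{10}
$$

On the cylinder $w=s+i\phi$, with $\phi$ taken modulo $2\pi$, put
$$
z=e^w,\qquad\lambda=\sinh w,\qquad\rho=\cosh w,\qquad v=(1,-i/z)^T.\tag{11}
$$
For $\Psi=1$ the Lax pair has the solution $ve^{-i\rho(x+\lambda t)}$. A prime will mean evaluation at $w'=i\pi-w$, which preserves $\lambda$ and reverses $\rho$. Thus $v'=(1,iz)^T$ and $\det(v,v')=2i\rho$. The *circle* $s=0$ covers the unstable segment $\lambda\in[-i,i]$. The lines $\phi=0,\pi$ cover the *real axis*.

Let $Q$ be the square $|s|<\min(\phi,\pi/2-\phi)$, which surrounds $\lambda\in(0,i)$. By the Darboux formula, the complete passage of an Akhmediev breather multiplies $Mv$ by a factor with one simple zero in $Q$. We therefore define $\mathcal N$ as the number of zeros of $\mathbf u^TMv$ in $Q$, averaged over unit vectors $\mathbf u\in\mathbb C^2$. Equivalently,
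$$
\mathcal N=\frac1{2\pi}\iint_Q\Delta\ln\|Mv\|\,ds\,d\phi.\tag{12}
$$

Fix $R=e^S$, of the order of a large power of $L$, at distance at least $1/L$ from $\mathcal K$. Then fix $r=R^{-C}$ with $C$ large. We work in $\Omega=\{|s|\le S\}$.

Let $d(w)=\mathrm{dist}(2\rho,\mathcal K)$. The *resonant points*, where $d=0$, lie on the circle or on the real axis. The set $d\le2r$ consists of tiny neighborhoods of them. Put
$$
\beta(t)=\max\Big(1,\ \epsilon^{1/2}\max_{x,\ \lambda\in[-i,i]}\|M\|\Big).
$$
By (10), $\|M\|\le2$ on the neighborhoods of the real resonant points. By (10) and the three-circles theorem, $\|M\|\le2\beta\epsilon^{-1/2}$ in the strip $|s|\le r^{1/3}$, which contains the other neighborhoods.

**Floquet solution.** At $t=0$, a solution of $\Phi_x=U\Phi$ has direction $v+\gamma v'$ if
$$
\gamma_x-2i\rho\gamma=\epsilon\,\frac{\xi z^{-2}-\xi^*}{2i\rho}+\epsilon(q_1\gamma+q_2\gamma^2).
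$$
Here $q_1,q_2$ are holomorphic in $w$, and are $O(L^C)$ where $d\ge r/2$. On periodic functions, $(\partial_x-2i\rho)^{-1}$ has sup-norm at most $C(L+1/d)$. For $d\ge r/2$, a contraction therefore gives a periodic solution, holomorphic in $w$:
$$
\gamma=\gamma_1+O(\epsilon^2L^C),\qquad\gamma_1=\epsilon\sum_k\frac{\xi_{-k}^*-z^{-2}\xi_k}{2\rho\,(k-2\rho)}\,e^{ikx}.\tag{13}
$$

Set $\psi=M(v+\gamma v')$. Up to a factor independent of $t$, it solves both Lax equations. So $\Gamma=\psi_2/\psi_1$ is periodic in $x$ and obeys
$$
\Gamma_x=2i\lambda\Gamma-\Psi^*-\Psi\Gamma^2,\qquad\partial_t\ln\psi_1=V_{11}+V_{12}\Gamma.\tag{14}
$$
For $|z|\asymp R$ and $d\ge1/4L$ we have
$$
\Gamma=-\frac{i\Psi^*}{z}+O\Big(\frac{L^{C_0}}{R^2}\Big),\qquad\psi_1=e^{-i\lambda\rho t}\Big(1+O\Big(\frac{L^{C_0}}R\Big)\Big).\tag{15}
$$
Indeed, inverting $\partial_x-2i\lambda$ and integrating by parts twice gives
$$\Gamma=\Psi^*/2i\lambda+O\big(L^{C_0}(R^{-2}+\|\Gamma\|_\infty^2)\big).$$
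The bound $\|\Gamma\|_\infty\le R^{-1/2}$ holds at $t=0$ and improves itself, so it persists. This proves the first formula. The second follows because $V_{11}+V_{12}\Gamma=-i\lambda\rho+O(L^{C_0}/R)$.

The behavior at $s=-S$ follows from the symmetry of the Lax pair,
$$
\psi(w')=iz\,\big(-\psi_2(w^*)^*,\ \psi_1(w^*)^*\big)^T.\tag{16}
$$

**Obstacle problem.** For $s>0$ define
$$
\frac{dg}{dw}=t\sqrt{m+\sinh^22w},\qquad g=\lambda\rho\,t+\frac{(1-m)t}{2z^2}+O(tz^{-6}).\tag{17}
$$
The radicand vanishes only on the circle, and the expansion of the root in $z$ has no constant term. So $g$ is holomorphic and single-valued. Let $H=\mathrm{Im}\,g$, extended evenly in $s$. It vanishes on the lines $\phi\in\frac\pi2\mathbb Z$, and $H(w')=H(w^*)=-H(w)$.

On the circle, $dg/dw$ is imaginary on the arcs $I_\pm=\{\pm\sin2\phi>\sqrt m\}$ and real elsewhere. Hence $H$ is constant on each arc, and $\partial_sH=0$ off the arcs. For $t>\Lambda$, the value on $I_+$ is
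$$
t\int_0^{\frac12\arcsin\sqrt m}\sqrt{m-\sin^22\phi}\;d\phi=\frac t2\big[E-(1-m)K\big]=\frac\Lambda2 .
$$
Thus $|H|\le\Lambda/2$ on the circle, and $H=\pm\Lambda/2$ on $I_\pm$. The function $H$ is harmonic off the arcs, while
$$
\Delta H=\pm2t\sqrt{\sin^22\phi-m}\;\delta(s)\quad\text{on }I_\pm.\tag{18}
$$
For $t\le\Lambda$ the arcs are empty.

In the half-strip $s>0$, $0<\phi<\pi/2$, the function $H-t\,\mathrm{Im}\,\lambda^2$ is bounded and harmonic, with boundary values in $[0,\Lambda/2]$. Therefore $H$ has the sign of $\sin2\phi$, and
$$
|H|\le\Lambda/2+t|\mathrm{Im}\,\lambda^2|,\qquad|\nabla H|\le t\big(\sqrt m+|\sinh2w|\big).\tag{19}
$$

Let $\chi$ be a smooth function of $d/r$, equal to 0 for $d\le r$ and to 1 for $d\ge2r$. Put $\hat\psi=M(v+\chi\gamma v')$.

**Lemma 1.** *In $\Omega$ we have $\|\hat\psi\|\le\beta L^Ce^H$ and $\|M\|\le\beta L^Ce^{|H|}$. For $|s|\le r^{1/3}$ we also have $\|Mv\|\le\beta L^Ce^H$.*

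*Proof.* Put $e^h=\beta L^{C_1}e^H$ with $C_1$ large, and let $u=\max(\ln\|\hat\psi\|-h,0)$. By (15)–(17), $u=0$ within distance $r$ of $\partial\Omega$. By the definition of $\beta$, also $u=0$ within distance $r$ of $I_+$.

The derivative $\bar\partial\hat\psi=\gamma Mv'\,\bar\partial\chi$ is supported near the resonant points. There $\epsilon\|M\|\le C\beta e^H$, because $e^H\ge c\,\epsilon^{1/2}$ near the circle and $H=O(1)$ near the real axis. Hence $\|\bar\partial\hat\psi\|\le r^2e^h$.

Suppose $u(w_0)>0$, and consider the disc of radius $r$ about $w_0$. On it, $h$ is superharmonic by (18) and varies by $O(1)$. By the Cauchy–Pompeiu formula, $\hat\psi$ differs there by $O(r^3e^h)$ from a holomorphic vector, whose log-norm is subharmonic. So $u(w_0)$ exceeds the mean of $u$ over the boundary of the disc by at most $Cr^3$.

The mean of $s^2$ over that boundary exceeds its central value by $r^2/2$. Therefore $u+3Crs^2$ can attain its maximum only where $u=0$. This gives $u\le3CrS^2\le1$, which is the first bound.

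For $|\rho|\ge r$, the second bound follows by expressing $M$ through $\hat\psi$ and $\hat\psi'$. For $|\rho|<r$ it follows from the maximum principle. The third follows from $\hat\psi-Mv=O(\epsilon L^C\|M\|)$. ∎

The next lemma compares two solutions, the second marked by a tilde. Their periods may differ, provided both are at most $L$ and $R$ avoids both lattices. In that case $d$ is the distance to the union of the lattices.

**Lemma 2.** *For a polynomial $P(\lambda)$ of degree at most 3 with bounded coefficients,*
$$
\oint_{\partial\Omega}P\,\tilde\psi\,\psi'^{\,T}dw=\oint_{d=r}P\,(\tilde\gamma_1-\gamma_1)\,\tilde Mv'\,(Mv')^T\,dw+O(\epsilon\beta\tilde\beta L^C).\tag{20}
$$

*Proof.* Deform $\partial\Omega$ to the small contours $d=r$. On them, by (13),
$$\tilde\psi\,\psi'^{\,T}=\tilde M\big[vv'^T+\tilde\gamma_1v'v'^T+\gamma_1'vv^T\big]M^T+O(\epsilon\beta\tilde\beta L^C).$$
The first term is holomorphic inside the contours. In the third, substitute $w\to w'$. This preserves the system of contours and its orientation, and reverses the sign of $dw$. ∎

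**Lemma 3.** *Let $F(z)$ be holomorphic between the circle $|z|=\eta$ and an outer contour enclosing $|z|=b\eta$, where $b\ge1$. Suppose $\|F\|\le e^b$ on the inner circle, and $\|F\|\le2$ on the outer contour and on the real axis. Then $\|F\|\le C$ for $|z|\ge b\eta$. In particular, the Laurent coefficient of $z^{-j}$ is at most $C(b\eta)^j$.*

*Proof.* In each half of the domain, the harmonic measure of the inner semicircle is at most $C\eta/|z|$. Hence $\ln\|F\|\le\ln2+Cb\eta/|z|$. ∎

## III. Saturation of the instability.

**Proposition.** *With probability at least $1-L^{-p}$, we have $\beta(t)\le L^C$ for all $t\le L/\ln^2L$.*

*Proof.* Let $\beta_*$ be a large power of $L$, and put $B=\beta_*\epsilon^{-1/2}$. The constants below do not depend on $\beta_*$. Suppose that $\beta$ first reaches $\beta_*$ at a time $t\le L/\ln^2L$. By symmetry, $\|M\|=B$ for some $x$ and some $w=i\phi_*$ with $0\le\phi_*\le\pi/2$.

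*Reduction to a resonant point.* Lemma 1 gives $H(i\phi_*)\ge\Lambda/2-C\ln L\ge\Lambda/4$. The gradient bound in (19), with $m\le4\Lambda/\pi t$, then gives $t\phi_*^2\ge c\Lambda\ge1$.

On the disc of radius $1/(t\phi_*)$ about $i\phi_*$ we have $t|\mathrm{Im}\,\lambda^2|\le C$. So $\|M\|\le L^CB$ there, by Lemma 1 and (19). On the diameter $s=0$ we have $\|M\|\le B$. By the two-constants theorem, $\|M\|\le CB$ on the concentric disc that is $\ln L$ times smaller. Cauchy's estimate then gives
$$\|M\|\ge B/2\qquad\text{for } s=0,\quad|\phi-\phi_*|\le c/(t\phi_*\ln L).$$
By Lemma 1, $H\ne0$ on this arc, so the arc lies in $0<\phi<\pi/2$. Along it, $2\rho=2\cos\phi$ varies by at least $c/(t\ln L)>2\pi/L$. It therefore contains a resonant point $w_k$, with $2\rho=k\in\mathcal K\cap(0,2)$ and $\lambda=\lambda_k$.

Now round $x$ and $t$ down to a fixed grid of mesh $L^{-C}$. By the equations for $M_x$ and $M_t$, this changes $\|M\|$ by at most a factor 2. Hence, for one of $L^C$ deterministic triples $(k,x,t)$, the following event occurs:
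$$
\mathcal B=\{\beta(t)\le\beta_*,\ \ \|M(\lambda_k;x,t)\|\ge B/4\}.
$$
On $\mathcal B$, Lemma 1 gives $H(w_k)\ge\Lambda/4$. Its third bound, applied at $w_k'$, and $|\det(v,v')|=k\ge2\pi/L$ then give
$$
\|Mv'\|\le1,\qquad\|Mv\|\ge L^{-C}B\qquad\text{at }w_k.\tag{21}
$$

*Variation of one mode.* Take two realizations in $\mathcal B$ that differ only in $\xi_k$, by an amount $\delta$. Apply (20) with $P=(\lambda^2+1)(\lambda+\lambda_k)$. The left side is $O(L^C)$, because the exponentials in (15) and (16) cancel.

By (13), the integrand on the right has only two poles, at $w_k$ and $w_k'$. By (21), the residue at $w_k$ is $O(\epsilon L^C)$. The residue at $w_k'$ has norm
$$\tfrac14\epsilon k|\delta|\,\|\tilde Mv(w_k)\|\,\|Mv(w_k)\|\ \ge\ L^{-C}\beta_*^2|\delta|.$$
Therefore $|\delta|\le L^C/\beta_*^2$.

So, for fixed values of the other modes, $\mathcal B$ confines $\xi_k$ to a disc of radius $L^C/\beta_*^2$. By (2), $\mathbb P(\mathcal B)\le L^C/\beta_*^2$. We sum over the triples and take $\beta_*$ to be a large enough power of $L$. ∎

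## IV. Fourth moment and period.

We prove Theorem 1 on the event of the Proposition, where $\beta$ can be absorbed into $L^C$.

**Amplitude.** Put $Y=e^{ig}\hat\psi$ on $2\le|z|\le R$. By Lemma 1, $\|Y\|\le L^C$. All resonant points in this annulus are real, so $\bar\partial Y=O(\epsilon L^C)$. Subtracting the Cauchy transform of $\bar\partial Y$ makes $Y$ holomorphic and changes it by $O(\epsilon L^C)$.

On the real axis $\|Y\|\le2$, because $M$ is unitary. On $|z|=R$ the same bound follows from (15). Thus Lemma 3 applies with $b=C\ln L$. By (15), the coefficient of $1/z$ in $Y_2$ is $-i\Psi^*+o(1)$. This proves $|\Psi|\le C\ln L$.

**Fourth moment.** By (15), the part of $Y_1$ with nonnegative powers is $1+o(1)$ for $|z|\le R/2$. By Lemma 3, the remaining part is $O(\ln L/|z|)$ for $|z|\ge C\ln L$. Hence, for large $C$, we have $|Y_1-1|\le1/2$ on both boundary circles of the annulus $C\ln L\le|z|\le R$, and therefore inside it.

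So $\ln Y_1$ is holomorphic and bounded in this annulus. Its coefficient of $z^{-2}$ is $O(\ln^2L)$, uniformly in $x$.

We now compute the box average of this coefficient on $|z|=R$. Using $\overline{\Psi_x\Gamma}=-\overline{\Psi\Gamma_x}$ and (14), we obtain
$$
\partial_t\overline{\ln\psi_1}=\Big[-i\lambda^2-\frac i2+i\overline{|\Psi|^2}+2\lambda\overline{\Psi\Gamma}\Big]+\frac i2\overline{(\Psi\Gamma)^2}.
$$
The bracket is conserved, since the wave action is conserved and $\partial_t(\Psi\Gamma)=\partial_x(V_{11}+V_{12}\Gamma)$. At $t=0$ we have $\Psi=1$ and $\Gamma=-i/z$, up to $O(\epsilon L^C)$. To that accuracy the bracket equals $-i\lambda\rho+i/2z^2$.

By (15), the last term is $-i\overline{|\Psi|^4}/2z^2+O(L^{C_0}R^{-3})$. Integrating in time and adding $ig$ from (17) gives
$$
\overline{\ln Y_1}=\frac i{2z^2}\Big[(2-m)t-\int_0^t\overline{|\Psi|^4}\,dt_1\Big]+O(L^{C_0}R^{-3}).
$$
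This proves (4).

**Number of breathers.** Wherever $|s|\le2$ and $H\ge-C$, we have
$$
\ln\|Mv\|=H+O(\ln L).\tag{22}
$$
The upper bound is Lemma 1. For the lower bound when $|\rho|\ge r$, we use $|\det(\hat\psi,\hat\psi')|\ge|\rho|$ and $\|\hat\psi'\|\le L^Ce^{-H}$. These give $\|\hat\psi\|\ge L^{-C}e^H$, while $\hat\psi-Mv=O(\epsilon L^Ce^H)$. When $|\rho|<r$, we have $H=O(1)$ and $\|Mv\|\ge\|v\|/\|M\|$.

The arcs $I_\pm$ stay at distance at least $\sqrt m/2\gg1/L$ from the vertices $0$ and $i\pi/2$ of $Q$. Choose smooth cutoffs $0\le\chi_-\le\mathbf 1_Q\le\chi_+$, both equal to 1 on $I_+\cap Q$. We take them supported in the rectangle $|s|\le2$, $0\le\phi\le\pi/2$, together with the discs of radius $2/L$ about those two vertices.

They can be chosen with $|\Delta\chi_\pm|\le C(\sigma+1/L)^{-2}$, where $\sigma$ is the distance to the nearer of the two vertices. Then $\iint|\Delta\chi_\pm|\le C\ln L$. Since $\Delta\ln\|Mv\|\ge0$, Green's formula with (18) and (22) gives
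$$
\mathcal N=\frac t\pi\int_{I_+\cap Q}\sqrt{\sin^22\phi-m}\;d\phi+O(\ln^2L).
$$
The integral equals $E(1-m)-mK(1-m)$. This proves (5) and completes the proof of Theorem 1. ∎

## V. Decay of the oscillations.

We prove Theorem 2 by showing that a shift in time is almost equivalent to a slight dilation of the noise spectrum.

By homogeneity we take $x=0$. We allow $\Lambda\le t\le2L/\ln^4L$, and put
$$\ell=t\ln^3L,\qquad A=\sqrt{1+\tau/t}.$$
We use boxes of lengths $\ell$, $A\ell$ and $L$, choosing $R$ separately for each comparison.

Gaussian noise satisfies (2) after conditioning on $|\zeta_k|\le L(1+|k|)$ for all $k$. This conditioning preserves independence and discards probability $O(e^{-L})$. The same holds in the smaller boxes, with their own lengths. By the Proposition, $\beta\le L^C$ up to time $t+\tau$ in each box, outside an event of probability $O(1/t)$.

Let $F=\min(|\Psi|,C\ln L)^n$. In the box $L$, Theorem 1 with large $p$ and the polynomial bound from the conservation laws give $\langle|\Psi|^n\rangle=\langle F\rangle+O(1/L)$. It is therefore enough to prove (8) for $F$.

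**Independence of the box length.** Write the noise in each box as the convolution of white noise with the periodized Gaussian kernel. Use the same white noise for the boxes $\ell$ and $L$, both centered at 0. Outside an event of probability $O(1/t)$, the two noises then differ by at most $e^{-c\ell^2}$ on $|x|\le\ell/4$.

For nonreal $\rho$, the function $\gamma_1$ at $x=0$ is, up to sign, the integral of $\epsilon e^{-2i\rho x}(\xi z^{-2}-\xi^*)/2i\rho$ over the half-line where the exponential decays. Hence
$$
|\tilde\gamma_1-\gamma_1|\le\epsilon L^Ce^{-\ell/2t}\qquad\text{for }|\mathrm{Im}\,\rho|=1/t,\quad|\mathrm{Re}\,\rho|\le3.
$$

Apply (20) with $P=1$. By (15) and (16), the $(1,1)$ entry of the left side is $2\pi i(\Psi-\tilde\Psi)+O(L^{C_0}/R)$.

On the right, choose $\rho_0\in(2,3)$ with $2\rho_0$ at distance at least $1/L$ from both lattices. Replace the small contours in $|\mathrm{Re}\,\rho|<\rho_0$ by the boundary of the set $|\mathrm{Im}\,\rho|\le1/t$, $|\mathrm{Re}\,\rho|\le\rho_0$. Since $\mathrm{Im}\,\lambda^2=\mathrm{Im}\,\rho^2$, Lemma 1 and (19) give $\|M\|\|\tilde M\|\le L^C/\epsilon$ on its long sides. On its short sides and on the remaining small contours, $H=O(1)$, so the integrand is $O(\epsilon L^C)$.

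Since $\ell/t=\ln^3L$, we obtain
$$
|\Psi(0,t)-\tilde\Psi(0,t)|\le1/L.\tag{23}
$$
The same holds for the boxes $A\ell$ and $L$ at time $t+\tau$.

**Dilation.** Now let $\Psi$ be the solution in the box $\ell$ at time $t$. Let $\tilde\Psi$ be the solution in the box $A\ell$ at time $\tilde t=A^2t=t+\tau$, with the following noise. For $0<k<2$ put
$$
\tilde\xi_{\pm k/A}=A^{-2}\,\frac{z_k}{\tilde z_k}\,\xi_{\pm k},\qquad z_k=e^{i\arccos(k/2)},\quad\tilde z_k=e^{i\arccos(k/2A)}.\tag{24}
$$
Draw the other coefficients independently, with the law of Theorem 2 for the box $A\ell$.

The resulting law differs from that of Theorem 2 only in $O(\ell)$ variances, each by a factor $1+O(1/t)$. The relative entropy is thus $O(\ell/t^2)$. By Pinsker's inequality, the total variation distance is $O(\sqrt\ell/t)$. The Proposition applies to this noise as well.

For $|\lambda|\ge\eta/2$, where $\eta=12/\sqrt t$, define
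$$
\tilde\rho=\rho/A,\qquad\tilde\lambda=\frac\lambda A\sqrt{1-\frac{\tau}{t\lambda^2}},\qquad\tilde z=\tilde\rho+\tilde\lambda,\qquad\mu=(\tilde z/z)^{1/2}.
$$
Then $\tilde\rho^2=\tilde\lambda^2+1$ and $\mu'=1/\mu$. The map preserves the circle and the real axis, and sends resonant points to resonant points. We evaluate all quantities with a tilde at the new point, and set
$$
G=(\mu\tilde\psi,\ \mu^{-1}\tilde\psi')\,(\psi,\psi')^{-1}.
$$
This matrix is invariant under $w\to w'$, so it is a function of $\lambda$.

We first show that $G$ is almost holomorphic across the resonant points. Let $X=(v,v')$, $\tilde X=(\mu\tilde v,\mu^{-1}\tilde v')$ and $D=\mu^2\tilde\gamma_1-\gamma_1$. On the rings $r\le d\le2r$,
$$
G=\tilde M\tilde X\begin{pmatrix}1&D'\\D&1\end{pmatrix}X^{-1}M^{-1}+O(\epsilon L^C).\tag{25}
$$
The matrix $\tilde XX^{-1}$ is holomorphic. At $\rho=0$ it could have at most a simple pole in $w$, and this is excluded because it is even about that point.

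The coefficient of $D$ in (25) has norm at most $C\|\tilde M\tilde v'\|\|Mv'\|/|\rho|$. This is $O(L^C)$ on the rings around the real resonant points. By Lemma 1, it is also $O(L^C)$ around the points of the circle with $\sin2\phi\ge0$. At all these points the term with $D$ is $O(\epsilon L^C)$.

The remaining resonant points are $z=\pm1/z_k$. By (13), the pole of $z\gamma_1$ at such a point depends on the noise only through $z_k\xi_k$ and $z_k\xi_{-k}$. The choice (24) makes the pole of $\tilde z\tilde\gamma_1$ identical, so $D$ is regular there. The term with $D'$ is treated by symmetry.

Thus, on each ring, $G$ is within $O(\epsilon L^C)$ of a function holomorphic inside it. We patch these functions together with $\chi$ and subtract the Cauchy transform of the $\bar\partial$-derivative. This makes $G$ holomorphic between $|\lambda|=\eta$ and $|z|=R$, at a cost $O(\epsilon L^C)$.

Next we check the hypotheses of Lemma 3, in the variable $\lambda$.

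- On the real axis, $M$ and $\tilde M$ are unitary. The matrices $X$ and $\tilde X$ have orthogonal columns, and the corresponding column norms are in the ratio $A^{-1/2}$. Hence $\|G\|\le2$.
- On $|\lambda|=\eta$, Eq. (19) gives $|H|+|\tilde H|\le C\sqrt\Lambda$. By Lemma 1, we may take $b=C(\ln L+\sqrt\Lambda)$.
- On $|z|=R$, we have $\tilde\lambda\tilde\rho\tilde t-\lambda\rho t=-\tau/2+O(R^{-2})$. So (15) and (16) give $\|G\|\le2$ and
$$
G_{12}=\frac{i}{2\lambda\sqrt A}\big(\Psi e^{i\tau/2}-A\tilde\Psi e^{-i\tau/2}\big)+O(L^{C_0}R^{-2}).
$$

Lemma 3 now yields
$$
\big|A\tilde\Psi(0,t+\tau)-e^{i\tau}\Psi(0,t)\big|\le C\,\frac{\ln L+\sqrt\Lambda}{\sqrt t}.\tag{26}
$$

**End of the proof.** We pass from the box $L$ to the box $\ell$ by (23), advance the time by (26), restore the law of the noise, and return to the box $L$ by (23). The total change of $\langle F\rangle$ is at most
$$
C(\ln L)^{n-1}\frac{\ln L+\sqrt\Lambda}{\sqrt t}+C(\ln L)^n\frac{\sqrt\ell}{t}.
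$$
Since $\ln L\le\Lambda$, this proves (8).

For (9), average $\langle|\Psi|^4\rangle$ over $[t,t+t_0]$ with $t_0=(t/\Lambda)^{1/4}$. By (4) and (6), the average is $2+O(m^2+\ln^2L/t_0)$. By (8), it differs from the value at time $t$ by at most $Ct_0(\ln L)^5(\Lambda/t)^{1/2}$. This proves (9). ∎

## VI. Dependence on the initial noise.

The noise of [3] has $\xi_k\propto L^{-1/2}e^{-k^2/\theta^2}e^{i\alpha_k}$, with independent uniform phases $\alpha_k$. It satisfies (2) for every fixed $\theta$. So does the second noise tested in [3], whose moduli carry additional random factors between $10^{-10}$ and 1. Theorem 1 therefore covers both.

Within the class (2), the laws (4) and (5) depend on the noise only through $\Lambda$. Its spectrum and distribution affect only the error terms. The limits $\kappa=2$ and $T=\pi$ do not depend on the noise at all. The transient does retain its amplitude: the accumulated deficit $\int_0^t(2-\overline{|\Psi|^4})\,dt_1$ has main term $mt$, which tends to $4\Lambda/\pi$. Spectra so narrow that $\theta^{-2}$ is comparable with $\Lambda$ are outside our results.

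Our constants are not explicit, so a comparison with [3] is only indicative. For $\epsilon=10^{-5}$, Eqs. (3) and (6) give $T\approx4.0$ at $t=20$ and $T\approx3.2$ at $t=200$. The periods of the moments reported in [3] at these times are about 4 and about 3.
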